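\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GS}{\mathrm{GS}}
\newcommand{\GOE}{\mathrm{GOE}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bsig}{\boldsymbol{\sigma}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Connectivity of Near-Ground States in Full RSB Spherical Spin Glasses}
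\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how far below the ground state energy one must go before the landscape of a full RSB spherical spin glass contains macroscopic connected sets.
For even mixtures, we show that depth $N^{1/3+o(1)}$ suffices to join some pair of antipodal points; $1/3$ is the barrier exponent predicted in the physics literature.
More generally, depth $d^{2/3}N^{1/3+o(1)}$ suffices for a $d$-dimensional sphere of near-ground states, and this is optimal once $d$ is slightly larger than $\sqrt N$.
In the other direction, all components are microscopic down to depth $N^{2/9-o(1)}$, so barriers grow polynomially despite marginal stability.
The proofs use a continuous family of trust-region trajectories, a recovery estimate for the edge of Dyson Brownian motion, and a three-replica interpolation bound.
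\end{abstract}

\section{Introduction}

A local maximum of a high-dimensional random function is \emph{marginally stable} if its Hessian has many nearly vanishing eigenvalues.
Sellke \cite{Sel24} showed that in even spherical spin glasses, this occurs at the ground state precisely under a form of full replica symmetry breaking (full RSB).
Otherwise the near-ground states split into small, well separated wells.
In the marginal case the flat directions are instead expected to fit together into an extended manifold of near-maxima.
At what energy does this manifold appear?
The limiting Hessian spectrum cannot tell, because it does not detect barriers of sub-extensive height.
Physicists have proposed that the relevant barriers are bounded, and also that they grow like $N^{1/3}$.
We construct the manifold at depth $N^{1/3}$, up to logarithms, and prove that it is absent at any depth polynomially smaller than $N^{2/9}$.

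We first define the model.
Let $\xi(q)=\sum_{p\ge2}\gamma_p^2q^p$ be a mixture function, and let $\mathbf G^{(p)}$ be independent tensors with i.i.d.\ standard Gaussian entries.
The Hamiltonian on $\cS_N=\{\bsig\in\bbR^N:\|\bsig\|^2=N\}$ is
\[
H_N(\bsig)=\sum_{p\ge 2}\frac{\gamma_p}{N^{(p-1)/2}}\la \mathbf G^{(p)},\bsig^{\otimes p}\ra,
\qquad
\E H_N(\bsig)H_N(\bsig')=N\xi\big(\la\bsig,\bsig'\ra/N\big).
\]
Throughout, $\xi$ is even and not quadratic, $\gamma_2>0$, and the radius of convergence exceeds $1+s_0$ for some $s_0>0$.
We assume that
\begin{equation}
\label{eq:frsb}
q\mapsto \xi''(q)^{-1/2}\quad\text{is concave on }[0,1+s_0].
\end{equation}
Concavity on $[0,1]$ is the usual condition for full RSB at zero temperature \cite{CS17,Sub21}.
It extends past $1$ automatically when the second derivative at $1$ is negative.
For example, $\xi(q)=q^2+cq^4$ satisfies \eqref{eq:frsb} for $0<c<1/12$.
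By \cite{CS17}, the Parisi order parameter and the limit of $\max H_N/N$ are
\[
\zeta(q)=\frac{\xi'''(q)}{2\xi''(q)^{3/2}},
\qquad
\GS=\int_0^1\sqrt{\xi''(q)}\,\de q .
\]
Condition \eqref{eq:frsb} says that $\zeta$ is non-decreasing.
Near-ground states of these models are marginally stable by \cite{Sel24}.

\subsection{Main Results}

We measure depth from the actual maximum and do not divide by $N$. Thus we set
\[
A(D)=\Big\{\bsig\in\cS_N: H_N(\bsig)\ge \max_{\cS_N}H_N-D\Big\}.
\]
We say a set \emph{contains a $d$-sphere} if it receives a continuous map $\phi$ from the unit sphere $S^d\subseteq\bbR^{d+1}$ with $\phi(-\omega)=-\phi(\omega)$.
For $A(D)$ and $d=1$, this means that some point is joined to its negative by a path in $A(D)$.
In general, the Borsuk--Ulam theorem shows that the image of $\phi$ meets every linear subspace of codimension $d$.
Below, $c,C>0$ depend only on $\xi$, and ``with high probability'' means with probability tending to $1$.

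\begin{theorem}
\label{thm:manifold}
Let $1\le d=d_N\le N-1$. The following hold with high probability.
\begin{enumerate}
\item[(a)] $A\big(d^{2/3}N^{1/3}\log^CN\big)$ contains a $d$-sphere.
\item[(b)] If $d\ge\sqrt N\log^8N$, then $A\big(c\,d^{2/3}N^{1/3}\big)$ contains no $d$-sphere.
\end{enumerate}
\end{theorem}

For a purely quadratic Hamiltonian, the depth at which a $d$-sphere appears is $N/2$ times the gap between the first and $(d+1)$-st eigenvalues of a GOE matrix, which has order $d^{2/3}N^{1/3}$.
Part (a) shows that the same depth suffices under \eqref{eq:frsb}, although the soft directions now change from point to point.

Full RSB is often described as the absence of an overlap gap, so the standard way of proving that a level set is disconnected is unavailable.
Our second result shows that there are nevertheless polynomial barriers around every near-ground state.

\begin{theorem}
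\label{thm:barrier}
Fix $\eps>0$. With high probability, every connected component of $A\big(N^{2/9}/\log^6N\big)$ has diameter at most $\eps\sqrt N$.
\end{theorem}

The two theorems together locate the first macroscopic component.

\begin{corollary}
\label{cor:depth}
Fix $\eps\in(0,2]$, and let $D_N$ be the infimum of those $D$ for which $A(D)$ has a component of diameter at least $\eps\sqrt N$.
With high probability,
\[
N^{2/9}\log^{-6}N\le D_N\le N^{1/3}\log^CN .
\]
\end{corollary}

We point out what is not proved here.
We expect $D_N=N^{1/3+o(1)}$, but we do not close the gap between the two exponents.
Theorem~\ref{thm:barrier} applies in particular to the exact maximizer, whereas the sphere in Theorem~\ref{thm:manifold} need not pass through it.
Finally, our results concern the energy landscape, and we make no claim about dynamics at positive temperature.

\subsection{Connections to Barrier Exponents}

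Relaxation times of stretched exponential order in the Sherrington--Kirkpatrick (SK) model were observed numerically in \cite{MY82}.
The exponent $1/3$ was predicted by Rodgers and Moore \cite{RM89} and is supported by simulations such as \cite{BM01}; see also \cite{AM22}.
On the rigorous side, \cite{BJ18} obtains extensive barriers from conditions of overlap gap type.
At low temperature, SK dynamics mixes exponentially slowly from the worst initial condition \cite{Sel25}, so the prediction must concern states near equilibrium.

The closest results to ours are the recent preprints \cite{OAI26a,OAI26b}.
They show that in the low temperature SK model, the logarithm of the mixing time from a Gibbs sample lies between $N^{1/10000}$ and $N^{1-1/40000000}$.
The model and the observable differ from ours, and neither result implies the other.
The scale $N^{1/3}$ also appears in the bound of Aronow and Lopatto \cite{AL26} on the finite-size correction to the SK ground state energy.
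To our knowledge, Theorem~\ref{thm:manifold} is the first connectivity result with the predicted exponent in any model with full RSB.

\subsection{On Marginal Stability}

Theorem~\ref{thm:barrier} is a counterpart of the clustering result of \cite{Sel24}, which holds at depth proportional to $N$ when marginal stability fails.
In discussing that result, \cite[Section 1.1]{Sel24} records a prediction from \cite[Section 9]{CK94} that under full RSB, depth $O(1)$ may already give components of macroscopic diameter.
With depth measured from the maximum, Theorem~\ref{thm:barrier} shows that this fails for every model considered here.

The proofs also indicate what the manifold looks like.
Any path of near-ground states is forced to be exponentially long: the one constructed for $d=1$ visits at least $\exp(N^{2/9-o(1)})$ macroscopically separated points.
Thus the flat directions do integrate to a connected set, but only to an extremely crumpled one.

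\subsection{Proof Ideas}

For Theorem~\ref{thm:manifold}(a) we move from the origin to the sphere by orthogonal steps, as in Subag's algorithm \cite{Sub21}.
We use about $1/\eta$ steps, where $\eta\asymp(d/N)^{1/3}$.
Each step maximizes the local quadratic approximation including its linear term, which reduces the discretization error to $O(N\eta^2)$.
The first step ranges over a $d$-sphere, and this produces the map $\phi$.
(Outputs of a different algorithm are connected by varying its random inputs in \cite{OAI26b}.)

There are two difficulties.
First, each step may remove a top eigenvector of the Hessian, and interlacing alone would lose far too much.
We show that the fresh randomness in later steps repairs the spectral edge, so that each removal costs only a polylogarithmic amount of energy.
Second, the trajectories depend chaotically on the first step, so a union bound over $\exp(\tilde O(d/\eta))$ of them is needed.
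Some trajectories will certainly meet atypical Hessians.
We therefore need exponential tails for the \emph{sum} of the losses along a trajectory, which we get by repeating the repair argument on all dyadic time scales.
Part (b) is a short argument in Morse theory, in the spirit of \cite{AF59}.

For Theorem~\ref{thm:barrier} we show that a triple violating ultrametricity at scale $\rho$ loses energy of order $N\rho^3$.
The cost of such violations was first computed by Franz, Parisi and Virasoro \cite{FPV93} using replicas.
Three-replica estimates of this kind are also the basis of \cite{OAI26a}, where they are called locking estimates.
Our construction determines the maximum up to $N^{1/3+o(1)}$, so we may take $\rho=N^{-2/9+o(1)}$.
A macroscopic path then contains a binary tree of depth $c/\rho$, which is too large to fit in $A(D)$ unless $D\gtrsim1/\rho$.

\subsection{Technical Preliminaries}

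From now on we work on the unit sphere, rescale $A(D)$ accordingly, and write
\[
f(x)=H_N(\sqrt Nx)/N,\qquad a(q)=\xi''(q).
\]
Then $f$ has covariance $\xi(\la x,y\ra)/N$, and $(\sqrt a)'=\zeta a$.
We always take $N$ sufficiently large.
The following is \cite[Proposition 2.3]{HS25}, combined with the Borell--TIS inequality.

\begin{proposition}
\label{prop:smooth}
For each $b>0$ there is $C_b$ such that with probability $1-e^{-bN}$, we have $\|\nabla^jf(x)\|_{\rm op}\le C_b$ for all $0\le j\le3$ and $\|x\|^2\le1+s_0$.
\end{proposition}

For a symmetric matrix $W$, let $\lambda_i(W)$ be its $i$-th largest eigenvalue and $\cN_W(y)$ the number of eigenvalues in $[y,\infty)$.
Its compression to a subspace $V$ is $W|_V$.
In any dimension at most $N$, $\GOE(t)$ is the Gaussian orthogonal ensemble with off-diagonal variance $t/N$.
Let
\[
\mu_{\theta,a}(\de y)=\frac{1}{2\pi a}\sqrt{(4a\theta-y^2)_+}\,\de y
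\]
be the semicircle measure of mass $\theta_+$. Its density is increasing in $\theta$.
We call $W$ \emph{$(a,\theta,L)$-full} if
\[
\cN_W(y)\ge N\mu_{\theta,a}[y,\infty)-L\qquad\forall\,y\in\bbR .
\]
The next two random matrix estimates are proved in Section~\ref{sec:rmt}.

\begin{lemma}
\label{lem:uniform}
For each $b>0$, the following holds with probability $1-e^{-bN}$. For all $0<\|x\|^2\le1+s_0$, the matrix $W=\nabla^2f(x)|_{x^\perp}$ satisfies
\[
\sup_y\big|\cN_W(y)-N\mu_{1,a(\|x\|^2)}[y,\infty)\big|\le\sqrt N\log^7N .
\]
\end{lemma}

\begin{proposition}
\label{prop:sliced}
Let $n\le\sqrt N$, $\eta=(a(1)-a(0))/n$ and $a_k=a(0)+k\eta$.
Let $(W_k)_{k\le n}$ be adapted to a filtration $(\cF_k)$, with $W_0\sim\GOE(a_0)$ on $\bbR^N$.
Suppose $W_{k+1}$ is obtained by compressing $W_k$ to an $\cF_k$-measurable hyperplane, and then adding a matrix whose conditional law given $\cF_k$ is $\GOE(\eta)$.

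Then there are reals $\theta_k\le1$ and integers $L_k\ge0$, determined by $W_0,\dots,W_k$, such that $W_k$ is $(a_k,\theta_k,L_k)$-full whenever $\theta_k\ge1/2$.
Moreover for $1\le k\le n$ and $u\ge k$, with probability $1-e^{-u}$,
\[
\sum_{j<k}\big(L_j+N\eta(1-\theta_j)\big)\le u\log^8N .
\]
\end{proposition}

\subsection{An Interpolation Bound for Exponential Moments}

Let $Q\succeq0$ be a $k\times k$ matrix with diagonal entries at most $1+s_0$, and let $m>0$. Set
\[
M_N(Q)=\max\Big\{N\sum_{i=1}^kf(x_i):\la x_i,x_j\ra=Q_{ij}\ \forall i,j\Big\},
\qquad
\psi_{N,m}(Q)=\frac1{mN}\log\E e^{mM_N(Q)} .
\]
We need a version of Guerra's bound \cite{Gue03} for coupled spherical models \cite{PT07,AZ22}.
Gaussian concentration is too weak at the scale $N^{1/3}$, so we state it for $\psi_{N,m}$ and include the proof.
The functions $\xi'$ and $a$ act entrywise on matrices, $\odot$ is the entrywise product, and $\la X,Y\ra=\Tr(X^\top Y)$.

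\begin{proposition}
\label{prop:guerra}
Let $\Phi$ be a piecewise linear path from $0$ to $Q$ with $\dot\Phi\succeq0$, and let $\Xi=\xi'(\Phi)$.
Let $\alpha\ge m$ be bounded and non-decreasing along the path.
Suppose $\dot B=\alpha\dot\Xi$ and $B(0)\succ0$. Then
\[
\psi_{N,m}(Q)\le\frac12\int\big(\la B,\dot\Phi\ra+\la B^{-1},\dot\Xi\ra\big)\,\de t .
\]
\end{proposition}

\begin{proof}
By approximation, assume $\alpha$ is a step function with values $\alpha_1<\dots<\alpha_r$.
Let $\Phi_j,\Xi_j,B_j$ be the values at the end of step $j$.
The Schur product theorem gives $\dot\Xi=a(\Phi)\odot\dot\Phi\succeq0$.
Hence $\Theta=\sum_{i,i'}\big(\Phi_{ii'}\xi'(\Phi_{ii'})-\xi(\Phi_{ii'})\big)$ has derivative $\la\Phi,\dot\Xi\ra\ge0$.

Consider the tree with leaves $\iota\in\mathbb N^r$.
Label the children of each vertex of depth $j-1$ by an independent Poisson process of intensity $e^{-\alpha_jy}\de y$, and let $y_\iota$ be the sum of the labels leading to $\iota$.
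Give the vertices independent marks, identically distributed in each generation, and let $X_\iota$ be a fixed function $X^{(r)}$ of the marks leading to $\iota$. Then
\begin{equation}
\label{eq:cascade}
\E\max_\iota(y_\iota+X_\iota)=\E\max_\iota y_\iota+X^{(0)},
\qquad
X^{(j-1)}=\alpha_j^{-1}\log\E_je^{\alpha_jX^{(j)}},
\end{equation}
where $\E_j$ integrates the $j$-th mark.
Indeed, adding i.i.d.\ copies of $X$ to the points of such a Poisson process translates its law by $\alpha_j^{-1}\log\E e^{\alpha_jX}$; see \cite[Chapter 2]{Pan13}.

Let $j(\iota,\iota')$ be the depth of the common ancestor.
Take independent copies $f^1,f^2,\dots$ of $f$, a Gaussian field $Z_\iota$ with covariance $N\Theta_{j(\iota,\iota')}$, and $N$ independent $\bbR^k$-valued Gaussian fields $h_{\iota,l}$ with covariance $\Xi_{j(\iota,\iota')}$.
For tuples $(x_i)$ with Gram matrix $Q$, compare
\[
U=N\sum_if^{\iota_1}(x_i)+Z_\iota
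\qquad\text{and}\qquad
U'=\sqrt N\sum_{i,l}(h_{\iota,l})_i\,(x_i)_l .
\]
The variances agree. Since $\xi$ is convex and $\Phi_0=0$, the covariances of $U$ are at least those of $U'$.
Slepian's inequality gives $\E\max(y+U)\le\E\max(y+U')$.
Also
\[
U'\le\frac N2\la B_r,Q\ra+\frac12\sum_lh_{\iota,l}^\top B_r^{-1}h_{\iota,l}.
\]
Step $j$ of the recursion \eqref{eq:cascade} sends $\frac12h^\top B_j^{-1}h$ to $\frac12h^\top B_{j-1}^{-1}h+\frac1{2\alpha_j}\log\frac{\det B_j}{\det B_{j-1}}$. Therefore
\[
\psi_{N,\alpha_1}(Q)+\frac12\int\alpha\la\Phi,\dot\Xi\ra\,\de t\le\frac12\la B_r,Q\ra+\frac12\int\la B^{-1},\dot\Xi\ra\,\de t .
\]
Integrating by parts and using $\psi_{N,m}\le\psi_{N,\alpha_1}$ completes the proof.
\end{proof}

For one replica take $\Phi(t)=t$, $\alpha=\max(\zeta,m)$ and $B(0)=\sqrt{a(0)}$.
Then $|B-\sqrt a|\le Cm$, so $\psi_{N,m}(1)\le\GS+Cm^2$.
With $m=N^{-1/3}$, Markov's inequality shows that with high probability
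\begin{equation}
\label{eq:max-upper}
\max_{\|x\|=1}f(x)\le\GS+N^{-2/3}\log N .
\end{equation}

\section{Proofs of Main Results}

Subsections~\ref{subsec:trajectory} and \ref{subsec:family} construct the spheres of Theorem~\ref{thm:manifold}(a), and Subsection~\ref{subsec:morse} proves part (b).
Subsection~\ref{subsec:triples} bounds the energy of non-ultrametric triples, from which Subsection~\ref{subsec:barrier} deduces Theorem~\ref{thm:barrier}.

\subsection{Energy Along a Single Trajectory}
\label{subsec:trajectory}

We may assume $d\le N/\log^{36}N$. Otherwise, for large $C$ the set in Theorem~\ref{thm:manifold}(a) is the whole sphere.
Put
\[
n=\lceil(N/d)^{1/3}\rceil,\qquad \eta=\frac{a(1)-a(0)}n\asymp(d/N)^{1/3},\qquad K=12d .
\]
Define $0=q_0<\dots<q_n=1$ by $a(q_k)=a_k=a(0)+k\eta$, and let
\[
\Delta_k=q_{k+1}-q_k,\qquad\Gamma_0=0,\qquad\Gamma_{k+1}=\int_{q_k}^{q_{k+1}}(a(q)-a_k)\,\de q .
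\]
Since $a$ is convex, $\Delta_k$ is non-increasing.
If $a-a(0)$ vanishes to order $r$ at the origin, then $\Delta_k\asymp\eta^{1/r}(k+1)^{1/r-1}$. In particular
\begin{equation}
\label{eq:steps}
\Delta_k\ge c\eta,\qquad\Delta_{k-1}\le C\Delta_k,\qquad \Delta_{n-1}\le C\eta,\qquad c\eta^2\le\Gamma_{k+1}\le\eta\Delta_k .
\end{equation}

For $\omega\in S^d$ we define orthogonal steps $v_0,\dots,v_{n-1}$ with $\|v_k\|^2=\Delta_k$. Write
\[
x_k=\sum_{j<k}v_j,\qquad V_k=\mathrm{span}(v_j:j<k),\qquad W_k=\nabla^2f(x_k)|_{V_k^\perp},
\]
and let $g_k$ be the projection of $\nabla f(x_k)$ on $V_k^\perp$.
The first step is $v_0=\sqrt{\Delta_0}\sum_i\omega_iu_i$, where $u_1,\dots,u_{d+1}$ are top orthonormal eigenvectors of $W_0$.
For $k\ge1$, let $\widetilde W_k$ be $W_k$ with its top $K$ eigenvalues lowered to $\lambda_K(W_k)$. We take $v_k$ to maximize
\begin{equation}
\label{eq:trust}
\varphi_k(v)=\la g_k,v\ra+\tfrac12\la v,\widetilde W_kv\ra
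\qquad\text{over }v\in V_k^\perp,\ \|v\|^2=\Delta_k,
\end{equation}
breaking ties by a fixed measurable rule.
Flattening the top of the spectrum is what will make $v_k$ continuous in $\omega$.
The optimality conditions for \eqref{eq:trust} give a multiplier $z_k$ such that
\begin{equation}
\label{eq:kkt}
(z_k-\widetilde W_k)v_k=g_k,\qquad \beta_k\equiv z_k-\lambda_K(W_k)\ge\|\Pi_kg_k\| .
\end{equation}
Here $\Pi_k$ projects on the top $K$ eigenvectors. The inequality holds because $\beta_k\ge0$ and $\beta_k\Pi_kv_k=\Pi_kg_k$.

Fix $\omega$, and let $\cF_k$ be generated by the previous steps and the values of $f,\nabla f,\nabla^2f$ on $V_k$.
This reveals exactly those components of the symmetrized disorder which have at most two indices in $V_k^\perp$.
By induction the other components remain independent Gaussians. So for $v\in V_k^\perp$,
\[
f(x_k+v)=f(x_k)+\la g_k,v\ra+\tfrac12\la v,W_kv\ra+f_k(v),
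\]
where given $\cF_k$ the field $f_k$ is centered Gaussian with covariance $\xi_k(\la v,v'\ra)/N$, for
\[
\xi_k(t)=\xi(q_k+t)-\xi(q_k)-\xi'(q_k)t-a_kt^2/2 .
\]
Note that $v_k$ is $\cF_k$-measurable. Differentiating the covariance shows that, given $\cF_k$, the following are independent:
\begin{enumerate}
\item[(i)] $f_k(v_k)$, a centered Gaussian with variance $\xi_k(\Delta_k)/N\le\eta\Delta_k^2/N$;
\item[(ii)] $g_{k+1}$, a Gaussian vector in $V_{k+1}^\perp$ with some $\cF_k$-measurable mean and covariance $(\Gamma_{k+1}/N)I$;
\item[(iii)] $W_{k+1}-W_k|_{V_{k+1}^\perp}$, a $\GOE(\eta)$ matrix.
\end{enumerate}
In particular Proposition~\ref{prop:sliced} applies.

We compare each step with a deterministic target $\tau_k$, and define the loss rate $\ell_k$:
\[
\tau_k=\Delta_k\sqrt{a_k}+\frac{\Gamma_k}{2\sqrt{a_k}},
\qquad
f(x_{k+1})-f(x_k)=\tau_k-\Delta_k\ell_k .
\]
Concavity of the square root gives $\int_{q_k}^{q_{k+1}}\sqrt a\le\Delta_k\sqrt{a_k}+\Gamma_{k+1}/(2\sqrt{a_k})$. Summing by parts and using \eqref{eq:steps},
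\begin{equation}
\label{eq:targets}
\GS-\sum_{k<n}\tau_k\le C\eta\sum_{k<n}\Gamma_k+C\Gamma_n\le C\eta^2 .
\end{equation}

\begin{lemma}
\label{lem:loss}
Fix $\omega\in S^d$ and $1\le k\le n$. With probability $1-3\exp(-kd\log^2N)$,
\[
\sum_{j<k}\ell_j\le k\eta^2\log^{11}N .
\]
\end{lemma}

\begin{proof}
Let $\theta_j,L_j$ be given by Proposition~\ref{prop:sliced}.
Consider a step $j\ge1$ with $\theta_j\ge1/2$ and $L_j\le N/10$, and drop the index $j$.
Let $\lambda_*=2\sqrt{a\theta}$ be the edge of $\mu_{\theta,a}$, and define quantiles by $N\mu_{\theta,a}[y_i,\infty)=i$.
Fullness gives $\lambda_i(\widetilde W)\ge y_{i+K+L}$ whenever $i+K+L\le N\theta$.
Since $K\le CN\eta^3$,
\begin{equation}
\label{eq:edge}
\lambda_K(W)\ge\lambda_*-C\Big(\frac{K+L}N\Big)^{2/3}\ge\lambda_*-C\Big(\eta^2+\frac L{N\eta}\Big).
\end{equation}
For $t\in\{\eta,2\eta,4\eta,\dots\}\cap(0,1]$, set $c_i(t)=(\lambda_*+t^2-y_{i+K+L})^{-1}$. Comparing sums with semicircle integrals,
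\[
\frac1N\sum_ic_i(t)\ge\sqrt{\theta/a}-Ct-\frac{K+L+1}{N\eta^2},
\qquad
\frac1N\sum_ic_i(t)^2\le\frac C\eta .
\]
Condition on $\cF_{j-1}$ and $W_j$, and let $g^{(i)}$ be the coordinates of $g$ in the eigenbasis of $W$.
By (ii) and Anderson's inequality, the lower tail of $\sum_ic_i(t)(g^{(i)})^2$ is heaviest when $g$ is centered.
The lower tail bound for weighted $\chi^2$ variables \cite[Lemma 1]{LM00} then yields a random $r\ge0$, with conditional tail $\bbP(r>u)\le e^{-u}\log N$, such that for all of these $t$,
\[
\frac1\Gamma\sum_ic_i(t)(g^{(i)})^2\ge\frac1N\sum_ic_i(t)-C\sqrt{\frac r{N\eta}} .
\]

Almost surely $\beta>0$, and then \eqref{eq:kkt} gives $2\varphi(v)=z\Delta+\la g,(z-\widetilde W)^{-1}g\ra$.
Let $w=(z-\lambda_*)_+$, and use the smallest admissible $t$ with $t^2\ge w$. We obtain
\[
\la g,(z-\widetilde W)^{-1}g\ra\ge\Gamma\Big(\sqrt{\theta/a}-C\sqrt w-C\eta-C\frac{L+r}{N\eta^2}\Big).
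\]
(If there is no such $t$, the right side is negative for large $C$.)
By \eqref{eq:edge}, $z\ge\lambda_*+w-C(\eta^2+L/(N\eta))$.
Moreover $\Gamma\le C\eta\Delta$ by \eqref{eq:steps}, so $w\Delta-C\Gamma\sqrt w\ge-C\eta^2\Delta$. Altogether,
\[
\varphi(v)\ge\tau-C\Delta\Big(\eta^2+(1-\theta)+\frac{L+r}{N\eta}\Big).
\]
For $j=0$, \eqref{eq:edge} gives the same bound on $\frac12\la v_0,W_0v_0\ra$ with $r=0$.

Next, by (i) we have $f_j(v_j)\ge-\Delta_j\sqrt{2r'\eta/N}\ge-\Delta_j(\eta^2+r'/(N\eta))$, where $2r'$ is conditionally $\chi^2_1$.
Since $W\succeq\widetilde W$, we conclude that
\begin{equation}
\label{eq:one-step}
\ell_j\le C\eta^2+\frac C{N\eta}\big(L_j+N\eta(1-\theta_j)+r_j+r_j'\big).
\end{equation}
Set $r_j=0$ at the steps not considered above, and take $u=kd\log^2N$.
The conditional expectations of $e^{r_j/2}$ and $e^{r'_j/2}$ are at most $C\log N$, so $\sum_{j<k}(r_j+r_j')\le u\log N$ with probability $1-2e^{-u}$.
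On the event in Proposition~\ref{prop:sliced}, the sum appearing there is at most $kd\log^{10}N\le CN\eta^2\log^{10}N=o(N\eta)$.
Hence every $j<k$ has $\theta_j\ge1/2$ and $L_j\le N/10$.
Summing \eqref{eq:one-step} and using $d\le CN\eta^3$ proves the lemma.
\end{proof}

\subsection{A Continuous Family of Trajectories}
\label{subsec:family}

\begin{proposition}
\label{prop:family}
With high probability, $\omega\mapsto x_n(\omega)$ is an odd continuous map from $S^d$ to the unit sphere, and
\[
\min_\omega f(x_n(\omega))\ge\GS-C\eta^2\log^{11}N .
\]
\end{proposition}

\begin{proof}
We first show a stability estimate on the event of Proposition~\ref{prop:smooth}.
For $\omega,\omega'\in S^d$ let $\eps_k=\max_{j<k}\|v_j-v'_j\|$, where primes refer to $\omega'$. Thus $\eps_1\le\|\omega-\omega'\|$.
We claim that for $k\ge1$ and some constant $C_1\ge1$,
\begin{equation}
\label{eq:stability}
\eps_{k+1}\le\frac{N^{C_1}}{\min(\beta_k,1)}\,\eps_k,
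\qquad
|\beta_k-\beta'_k|\le N^{C_1}\eps_{k+1}.
\end{equation}
Indeed, some orthogonal map within $N^C\eps_k$ of the identity carries $(V'_k)^\perp$ to $V_k^\perp$.
After applying it, the pairs $(g_k,W_k)$ and $(g'_k,W'_k)$ differ by at most $N^C\eps_k$.
The same holds for $\widetilde W_k$, because $\lambda_K$ is Lipschitz and so is $W\mapsto\min(W,\lambda)$ in Frobenius norm.
By \eqref{eq:kkt} and optimality of $v'_k$,
\[
\frac{\beta_k}2\|v_k-v_k'\|^2\le\varphi_k(v_k)-\varphi_k(v'_k)\le(\varphi_k-\varphi_k')(v_k)-(\varphi_k-\varphi'_k)(v'_k)\le N^C\eps_k\|v_k-v'_k\| .
\]
This gives the first bound. The second follows from $z_k\Delta_k=\la g_k,v_k\ra+\la v_k,\widetilde W_kv_k\ra$.

For fixed $\omega$, the vector $\Pi_kg_k$ is conditionally Gaussian in dimension $K=12d$, with variance $\Gamma_k/N\ge cN^{-5/3}$ in each coordinate.
A standard Gaussian vector $Z$ of this dimension has $\E\|Z\|^{-10d}\le1$.
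So \eqref{eq:kkt} and Anderson's inequality give $\E[\min(\beta_k,1)^{-10d}\mid\cF_{k-1}]\le N^{10d}$.
With $C_2=2(C_1+1)$, Markov's inequality yields
\begin{equation}
\label{eq:product}
\prod_{1\le j<k}\frac{N^{C_1}}{\min(\beta_j,1)}\le N^{C_2k}
\qquad\text{with probability }1-N^{-5C_2dk}.
\end{equation}

For each $k\le n$, choose a deterministic $N^{-3C_2k}$-net of $S^d$ with at most $N^{4C_2dk}$ points.
With high probability, \eqref{eq:product} and the conclusion of Lemma~\ref{lem:loss} hold for every $k$ and every $\omega$ in the $k$-th net.
Given any $\omega'$ and $k$, compare with the nearest $\omega$ in that net.
Then $\eps_k\le N^{-2C_2k}$, while $\beta_{k-1}\ge N^{C_1-C_2k}$ if $k\ge2$. Hence
\[
\beta'_{k-1}>0\quad(k\ge2),\qquad\qquad\sum_{j<k}\ell'_j\le2k\eta^2\log^{11}N .
\]
Thus all gaps are positive for every parameter. The maximizers in \eqref{eq:trust} are therefore unique, and they are continuous by \eqref{eq:stability}.
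Uniqueness and evenness of $f$ show that they are odd in $\omega$.
Finally, $\Delta_j$ is non-increasing with sum $1$, so summation by parts gives $\sum_{j<n}\Delta_j\ell'_j\le2\eta^2\log^{11}N$.
Combining this with \eqref{eq:targets} finishes the proof.
\end{proof}

Theorem~\ref{thm:manifold}(a) follows from Proposition~\ref{prop:family} and \eqref{eq:max-upper}.
Taking $d=1$, we also record that with high probability
\begin{equation}
\label{eq:max-lower}
\max_{\|x\|=1}f(x)\ge\GS-N^{-2/3}\log^{12}N .
\end{equation}

\subsection{Optimality in High Dimension}
\label{subsec:morse}

\begin{proof}[Proof of Theorem~\ref{thm:manifold}(b)]
Let $\delta=c(d/N)^{2/3}$ with $c$ small.
By Lemma~\ref{lem:uniform}, for every $0<\|x\|^2\le1+s_0$ the matrix $\nabla^2f(x)|_{x^\perp}$ has at most $d-2$ eigenvalues in $[2\sqrt{a(\|x\|^2)}-4\delta,\infty)$.
Choose a smooth function $\lambda\ge2\sqrt a-4\delta$ on $[0,1+s_0]$, with equality on $[0,1]$, and so large beyond $1$ that
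\[
F(x)=f(x)-\frac12\int_0^{\|x\|^2}\lambda(q)\,\de q
\]
is negative when $\|x\|^2=1+s_0$.
We have $F(0)=0$, and $F\ge\delta/2$ on $A(N\delta)$ by \eqref{eq:max-lower}.
Since $\nabla^2F(x)|_{x^\perp}=\nabla^2f(x)|_{x^\perp}-\lambda(\|x\|^2)I$, interlacing gives $\lambda_d(\nabla^2F(x))<0$ for all $x\ne0$.

Perturb $F$ slightly in $C^2$, keeping it even, so that it is Morse on $\{F>\delta/8\}$.
Choose a regular value $t\in(\delta/5,\delta/3)$.
Then $X=\{F\ge t\}$ is compact, contains $A(N\delta)$, and avoids both the origin and the outer boundary.
Every critical point of $-F$ in $X$ has index at most $d-1$.
So $X/\{\pm1\}$ has the homotopy type of a complex of dimension at most $d-1$, and the first Stiefel--Whitney class of the double cover satisfies $w_1^d=0$.
An odd map $S^d\to X$ would pull $w_1^d$ back to the nonzero class in $H^d(\mathbb{RP}^d;\mathbb Z_2)$, which is impossible.
\end{proof}

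\subsection{The Cost of Non-Ultrametric Triples}
\label{subsec:triples}

We consider three replicas, of which the closest two have slightly different overlaps with the third:
\[
Q(q,h,\kappa)=
\begin{pmatrix}
1&q+h&q+2\kappa h\\
q+h&1&q-2\kappa h\\
q+2\kappa h&q-2\kappa h&1
\end{pmatrix}.
\]

\begin{proposition}
\label{prop:triple}
There are $s,\kappa_0\in(0,1/10)$ with the following property.
Suppose $1-s\le q<q+h\le1$, $|\kappa|\le\kappa_0$ and $0<m\le s$.
If $Q=Q(q,h,\kappa)\succeq0$, then for all $N\ge3$,
\[
\psi_{N,m}(Q)\le3\,\GS-c\kappa^2h^3+Cm^2 .
\]
\end{proposition}

Our interpolation path needs room above the largest overlap $q+h$, which may be close to $1$.
We create this room by enlarging the sphere.

\begin{lemma}
\label{lem:extend}
For $0<s\le s_0$, we have
$\psi_{N,m}(Q)\le\limsup_{N'\to\infty}\psi_{N',m}(Q+sI)-3\int_1^{1+s}\sqrt a$.
\end{lemma}

\begin{proof}
Concatenating $k$ triples with Gram matrix $Q$ and dividing by $\sqrt k$ gives such a triple in dimension $kN$.
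As in \cite{GT02}, convexity of $\xi$ and Slepian's inequality show that $M_{kN}(Q)$ stochastically dominates a sum of $k$ independent copies of $M_N(Q)$.
Hence $\psi_{N,m}(Q)\le\psi_{kN,m}(Q)$, and it suffices to work in dimension $N'\to\infty$ with all other parameters fixed.

Fix $\eps,b>0$ and assume the events of Proposition~\ref{prop:smooth} and Lemma~\ref{lem:uniform}.
Following \cite{Sub21}, move each point of an optimal triple outward by $T$ steps of squared length $s/T$.
Choose each step orthogonal to the original triple, to all earlier steps, and to the current gradient.
These are boundedly many constraints, so at radius $\sqrt t$ the step can have Hessian Rayleigh quotient at least $2\sqrt{a(t)}-o(1)$.
For large $T$, Taylor expansion gives
\[
M_{N'}(Q+sI)\ge M_{N'}(Q)+N'\Big(3\int_1^{1+s}\sqrt a-\eps\Big).
\]
Since $\E e^{2mM_{N'}(Q)}\le e^{CN'}$, for large $b$ the exceptional event contributes $o(1)$ to $\E e^{mM_{N'}(Q)}\ge1$.
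The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triple}]
We apply Proposition~\ref{prop:guerra} to $Q+sI$, with $s\le s_0$ and $\kappa_0$ small. Define the column vectors
\[
\one=(1,1,1),\quad p=(1,1,0),\quad w=(0,0,1),\quad e=(1,-1,0),\quad v=\one+\kappa e,
\]
and write $[x,y]=xy^\top+yx^\top$.
The path consists of six consecutive stages, each with its own time variable $t$:
\[
\begin{array}{c|c|c|c}
\text{stage}&\text{range of }t&\dot\Phi&\alpha\\ \hline
0&[0,q-h]&\one\one^\top&\max(\zeta(t)/3,m)\\
1&[q-h,q]&vv^\top&\zeta(t)/3\\
2&[q,q+h]&pp^\top&\zeta(t)/2\\
3&[q,q+h]&ww^\top&\zeta(t)\\
4&[q+h,q+2h]&I+\kappa[e,w-p]-\kappa^2ee^\top&\zeta(t)\\
5&[q+2h,1+s]&I&\zeta(t)
\end{array}
\]
The increments are positive semi-definite and add up to $Q+sI$.
Since $\zeta$ is non-decreasing and $\zeta(1)>0$, the function $\alpha$ is non-decreasing and at least $m$ when $s$ is small.
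We solve $\dot B=\alpha\dot\Xi$ backward from the terminal value $\sqrt{a(1+s)}\,I$.

Let $\Lambda=\diag(\sqrt{a(\Phi_{ii})})$, $Y=B-\Lambda$ and $P=\dot\Xi-\Lambda\dot\Phi\Lambda$. Then
\begin{equation}
\label{eq:YP}
\dot Y=\alpha\,a(\Phi)\odot\dot\Phi-\diag\big((\zeta a)(\Phi_{ii})\dot\Phi_{ii}\big),
\qquad
P_{ij}=\Big(a(\Phi_{ij})-\sqrt{a(\Phi_{ii})a(\Phi_{jj})}\Big)\dot\Phi_{ij}.
\end{equation}
Thus $Y=P=0$ in stage 5, and $Y=O(h)$ in stages 1--4.
Going backward through stage 0 subtracts from $B$ a multiple of $\one\one^\top$ with norm $\sqrt{a(q-h)}-\sqrt{a(0)}+O(m)$.
Hence $B\succeq cI$ throughout.
As $P$ has zero diagonal, we have the identity
\[
\la B,\dot\Phi\ra+\la B^{-1},\dot\Xi\ra=2\la\Lambda,\dot\Phi\ra+\la YB^{-1}Y,\dot\Phi\ra+\la B^{-1}-\Lambda^{-1},P\ra .
\]
The first term on the right integrates to $6\int_0^{1+s}\sqrt a$.
Let $\mathcal R_0$ and $\mathcal R$ be the integrals of the other two terms over stage 0 and over stages 1--4, respectively.
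By Lemma~\ref{lem:extend}, it remains to show that $\mathcal R_0+\mathcal R\le-c\kappa^2h^3+Cm^2$.

\smallskip
\emph{Stages 1--4.}
When $\kappa=0$, \eqref{eq:YP} gives $P=0$ and $Y\dot\Phi=0$.
Indeed $Y$ vanishes in stages 3 and 4, is a multiple of $ee^\top$ in stage 2, and annihilates $\one$ in stage 1.
Hence $\mathcal R=0$ at $\kappa=0$.
Exchanging the first two replicas shows that $\mathcal R$ is even in $\kappa$.

Parametrize each stage linearly by $\tau\in[0,1]$, and put $u=1-\tau$.
By \eqref{eq:YP}, both $Y/h$ and $P/h$ extend smoothly to $h=0$. So $\mathcal R/h^3$ is a smooth function of $(\kappa,h,q)$ near $(0,0,1)$.
At $h=0$ we have $Y/h=(\zeta a)(q)\,\widehat Y$, where in stages 1, 2, 3, 4 respectively
\[
\widehat Y=-Z+\tfrac12ee^\top+u\big(\diag(v_i^2)-\tfrac13vv^\top\big),
\qquad
-Z+\tfrac u2ee^\top,
\qquad
-Z,
\qquad
-uZ .
\]
Here $Z=\kappa[e,w]+\frac{\kappa^2}2(pp^\top-ee^\top)$ is the off-diagonal part of $\dot\Phi$ in stage 4.
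Let $\mathsf d_{ij}=(\Phi_{ii}+\Phi_{jj}-2\Phi_{ij})/h$.
At $h=0$ we also have $P_{ij}/h=-\frac12a'(q)\mathsf d_{ij}\dot\Phi_{ij}$.
Using $a'=2\zeta a^{3/2}$, we find that $\mathcal R/h^3$ equals $\zeta(q)^2a(q)^{3/2}\mathcal G(\kappa)$ at $h=0$, where
\[
\mathcal G(\kappa)=\sum_{\text{stages}}\int_0^1\Big(\la\widehat Y^2,\dot\Phi\ra+2\sum_{i<j}\widehat Y_{ij}\,\mathsf d_{ij}\,\dot\Phi_{ij}\Big)\de\tau .
\]
Each term is $O(\kappa^2)$.
In stage 1 we have $\widehat Yv=2\kappa ue+O(\kappa^2)$, $\mathsf d_{12}=4\kappa^2\tau$ and $\mathsf d_{13}=\kappa^2\tau$.
In stage 2 we have $\mathsf d_{12}=4\kappa^2$, and in stage 4 we have $\mathsf d_{13}=2+2\tau+O(\kappa)$.
The coefficients of $\kappa^2$ are therefore:
\[
\begin{array}{c|cccc|c}
&\text{stage 1}&\text{stage 2}&\text{stage 3}&\text{stage 4}&\text{total integral}\\ \hline
\la\widehat Y^2,\dot\Phi\ra&8u^2&0&2&4u^2&6\\
(i,j)=(1,2)&-4\tau(\frac12+\frac u3)&-2u&0&0&-20/9\\
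(i,j)=(1,3)\text{ or }(2,3)&-\tau u/3&0&0&-2u(1+\tau)&-25/18
\end{array}
\]
This gives
\[
\mathcal G(\kappa)=\Big(6-\frac{40}9-\frac{50}9\Big)\kappa^2+O(\kappa^4)=-4\kappa^2+O(\kappa^4).
\]
By continuity, $\partial_\kappa^2(\mathcal R/h^3)\le-c$ near $(0,0,1)$.
Since $\mathcal R$ is even in $\kappa$ and vanishes at $\kappa=0$, we get $\mathcal R\le-c\kappa^2h^3$ when $s$ and $\kappa_0$ are small.

\smallskip
\emph{Stage 0.}
At the start of stage 1, $\widehat Y\one=-\kappa e-\kappa^2p+(v_i^2-v_i)_i=0$.
So at that time $Y\one/h$ is a smooth function which vanishes when $h=0$ and also when $\kappa=0$. Hence $\|Y\one\|\le C|\kappa|h^2$ there.
During stage 0 we have $P=0$ and $\dot Y\one=(3\alpha-\zeta)a\one=O(m)$. Therefore
\[
\mathcal R_0\le C\sup\|Y\one\|^2\le C(\kappa^2h^4+m^2).
\]
Since $h\le s$, decreasing $s$ completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:barrier}}
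\label{subsec:barrier}

Set
\[
D=N^{2/9}\log^{-6}N+1,\qquad\rho=N^{-2/9}\log^5N,\qquad\delta=\kappa_0\rho .
\]
Call a triple $(x,y,z)$ of unit vectors \emph{forbidden} if for some $q\ge1-s$,
\[
\{\la x,z\ra,\la y,z\ra\}=\{q-\delta,q+\delta\},\qquad\la x,y\ra\ge q+\rho .
\]

\begin{lemma}
\label{lem:forbidden}
With high probability, $A(D)$ contains no forbidden triple.
\end{lemma}

\begin{proof}
The Gram matrix of a forbidden triple is $Q(q,h,\kappa)$ with $h\ge\rho$ and $2|\kappa|h=\delta$. Hence $|\kappa|\le\kappa_0$ and $\kappa^2h^3\ge c\rho^3$.
Proposition~\ref{prop:triple} with $m=N^{-1/3}$ shows that for each such $Q$,
\[
\bbP\big(M_N(Q)\ge3N\,\GS-cN^{1/3}\log^{15}N\big)\le e^{-\log^2N}.
\]
Take a union bound over an $N^{-4}$-net of these matrices.
Any triple can be written as $UQ^{1/2}$, where $U$ has orthonormal columns.
Replacing $Q$ by the nearest net point moves the triple by $O(N^{-2})$, which is negligible by Proposition~\ref{prop:smooth}.
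On the other hand, \eqref{eq:max-lower} shows that any triple in $A(D)$ has total energy at least $3N\,\GS-6N^{1/3}\log^{12}N$.
\end{proof}

\begin{lemma}
\label{lem:tree}
Fix $0<\eps_0\le s/2$. Suppose $A(D)$ contains no forbidden triple, and contains a path whose endpoints have overlap at most $1-\eps_0$.
Then $A(D)$ contains $2^J$ points with pairwise overlaps in $[0,1-\eps_0/2]$, where $J=\lfloor\eps_0/(6\rho)\rfloor$.
\end{lemma}

\begin{proof}
Let $x,z\in A(D)$ with $\la x,z\ra\ge1-s+\delta$.
Suppose a path in $A(D)$ starts at $x$ and keeps overlap at least $\la x,z\ra+2\rho$ with $x$.
Then every $y$ on the path satisfies
\begin{equation}
\label{eq:locked}
|\la y,z\ra-\la x,z\ra|<2\delta ,
\end{equation}
since a point where equality holds would form a forbidden triple with $x$ and $z$.

Let $t_j=1-\eps_0+3j\rho$.
A \emph{$j$-arc} is a path in $A(D)$ from some $x$ to some $z$, with $\la x,z\ra=t_j$ and $\la x,y\ra\ge t_j$ for all $y$ on the path.
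An initial segment of the given path is a $0$-arc.
Each $j$-arc with $j<J$ contains two $(j+1)$-arcs: one is an initial segment starting from $x$, and the other is an initial segment of the reversed path starting from $z$.

Let $y$ and $y'$ lie on the first and second of these.
By \eqref{eq:locked}, $|\la y,z\ra-t_j|<2\delta$.
Applying \eqref{eq:locked} to the second arc, with $y$ as the third point, gives $|\la y,y'\ra-t_j|<4\delta$.
We iterate $J$ times and choose one point from each final arc.
\end{proof}

To conclude, we bound the size of $A(D)$ by comparison with an independent Hamiltonian, as in \cite{CDD13}.

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Let $H_N'$ be an independent copy of $H_N$.
For $t\in(0,\pi/2)$, the Hamiltonian $H_N\cos t+H'_N\sin t$ has the law of $H_N$. Restricting it to $A(D)$ gives
\[
\E\max H_N\ge(\E\max H_N-D)\cos t+\sin t\cdot\E\max_{A(D)}H'_N .
\]
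Taking $t=\sqrt{D/N}$ yields $\E\max_{A(D)}H_N'\le C\sqrt{ND}$.

Let $\eps_0=\min(\eps^2/2,s/2)$.
The conditional expectation of $\max_{A(D)}H'_N$ given $H_N$ is non-negative.
By Sudakov minoration it is at least $c\sqrt{\eps_0NJ}$ whenever the conclusion of Lemma~\ref{lem:tree} holds.
So that conclusion has probability at most $C\sqrt{D/(\eps_0J)}=o(1)$.

Finally, each component of $A(D-1)$ lies in a single path component of $A(D)$.
If its diameter in $\cS_N$ exceeds $\eps\sqrt N$, then $A(D)$ contains a path as in Lemma~\ref{lem:tree}.
By Lemma~\ref{lem:forbidden} and the previous paragraph, this has probability $o(1)$.
\end{proof}

\section{Random Matrix Estimates}
\label{sec:rmt}

Here we prove Lemma~\ref{lem:uniform} and Proposition~\ref{prop:sliced}.
For a measure $\nu$ of mass at most $1$, let $G_\nu(z)=\int(z-y)^{-1}\nu(\de y)$.
Its free convolution with a semicircle is the measure $\nu_t$ of the same mass determined by
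\[
G_{\nu_t}(z)=G_\nu(w),\qquad w=z-tG_{\nu_t}(z),\qquad\im z>0;
\]
see \cite{Bia97}. Taking imaginary parts and then applying Cauchy--Schwarz gives
\begin{equation}
\label{eq:subordination}
\int\frac{\nu(\de y)}{|w-y|^2}<\frac1t,\qquad|G_{\nu_t}(z)|\le t^{-1/2}.
\end{equation}
In particular $\nu_t$ has a bounded density.
The transform of $\mu_{\theta,a}$ solves $zG-aG^2=\theta$, and $(\mu_{\theta,a})_t=\mu_{\theta,a+t}$.

\subsection{Rigidity with Gaussian Tails}

The next lemma is proved by the method of characteristics of Huang and Landon \cite{HL16}.
We give the argument because we need the full tail in $r$.

\begin{lemma}
\label{lem:rigidity}
Let $W$ be a symmetric matrix of size $M\le N$ with $\|W\|_{\rm op}\le C$.
Let $\nu$ be a measure of mass $M/N$ on $[-C,C]$ with $\sup_y|\cN_W(y)-N\nu[y,\infty)|\le1$.
Let $X\sim\GOE(t)$, where $N^{-1}\le t\le C$.
For every $r\ge1$, with probability $1-e^{-r^2}$,
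\[
\sup_y\big|\cN_{W+X}(y)-N\nu_t[y,\infty)\big|\le r\log^5N .
\]
\end{lemma}

\begin{proof}
Put $R=r\log^4N$. We may assume $R\le M/2$. Let
\[
\mathcal D=\big\{z=y+ib:\ |y|\le N,\ 0<b\le N^3,\ Nb\,|\im G_{\nu_t}(z)|\ge R\big\}.
\]
By \eqref{eq:subordination}, $b\ge N^{-3/2}$ on $\mathcal D$.
Fix $z\in\mathcal D$, and for $u\in[0,t]$ set
\[
g=G_{\nu_t}(z),\qquad\varrho=-\im g,\qquad z_u=z-(t-u)g,\qquad b_u=\im z_u .
\]
Then $\dot b_u=-\varrho$, $b_0/b_t\le N^2$ and $g=G_\nu(z_0)$.
Let $X_u$ be matrix Brownian motion with $X_t=X$, and put $\mathbf R_u=(z_u-W-X_u)^{-1}$ and $E_u=\frac1N\Tr\mathbf R_u-g$.
Integration by parts gives $|E_0|\le\pi/(Nb_0)$, and It\^o's formula gives
\[
\de E_u=\frac{\Tr\mathbf R_u^2}N\,E_u\,\de u+\frac{\Tr\mathbf R_u^3}{N^2}\,\de u+\frac{\Tr(\mathbf R_u^2\,\de X_u)}N .
\]
Stop when $|E_u|$ reaches $\varrho/\log N$. Until then, $\frac1N\Tr(\mathbf R_u\mathbf R_u^*)\le(1+1/\log N)\varrho/b_u$.
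So up to time $u$, the second term integrates to at most $2/(Nb_u)$, and the martingale term has quadratic variation at most $2/(Nb_u)^2$.
Consider the $O(\log N)$ dyadic ranges of $b_u$ separately.
With probability $1-e^{-cr^2\log^2N}$, the stopped martingale is at most $r\log N/(Nb_u)$ in absolute value for all $u$.
On this event Gr\"onwall's inequality gives
\[
|E_u|\le\frac{Cr\log N}{Nb_u}+\int_0^u\frac{Cr\log N}{Nb_v}\cdot\frac{\varrho}{b_v}\Big(\frac{b_v}{b_u}\Big)^{1+1/\log N}\de v\le\frac{Cr\log^2N}{Nb_u}.
\]
This is less than $\varrho/\log N$ because $z\in\mathcal D$, so the process is never stopped.

Let $\hat\nu$ give mass $1/N$ to each eigenvalue of $W+X$, and take a union bound over an $N^{-10}$-net of $\mathcal D$.
With probability $1-e^{-r^2}$, we have $\|W+X\|_{\rm op}<N$ and
\begin{equation}
\label{eq:local-law}
|G_{\hat\nu}(z)-G_{\nu_t}(z)|\le\frac{Cr\log^2N}{N\im z}\qquad\forall\,z\in\mathcal D .
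\end{equation}
To pass to counting functions, note that any finite measure $\mu$ satisfies, at $z=y+ib$,
\[
\pi\mu[y,\infty)=\int\arg(z-y')\,\mu(\de y')-b\re G_\mu(z)+O\big(b\,|\im G_\mu(z)|\big).
\]
This is checked directly for point masses.
The function $Nb|\im G_{\nu_t}(y+ib)|$ increases in $b$. We use the value $b\le N^3$ at which it equals $R$.
By \eqref{eq:local-law}, the last two terms then contribute $O(R/N)$ to the difference between $\hat\nu$ and $\nu_t$.
The first term has $b$-derivative $\re G_\mu(z)$, and its values for the two measures differ by $O(N^{-2})$ at $b=N^3$.
Integrating \eqref{eq:local-law} shows that it also contributes $O(R/N)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
For fixed $x$, the matrix $\nabla^2f(x)|_{x^\perp}$ is $\GOE(a(\|x\|^2))$ of size $N-1$.
Apply Lemma~\ref{lem:rigidity} with zero initial matrix and $r=\sqrt N\log N$, at each point of an $N^{-2}$-net of directions and radii.
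The net has $N^{O(N)}$ points, and Proposition~\ref{prop:smooth} extends the bound to all $x$.
\end{proof}

\subsection{Recovery of the Spectral Edge}

Removing the top $L$ eigenvalues lowers the edge of a semicircle by about $(L/N)^{2/3}$.
We show that after adding noise of variance $t$, only a shift of order $L/(Nt)$ remains.

\begin{lemma}
\label{lem:recovery}
There is a constant $C_0$ with the following property.
Let $W$ be $(a,\theta,L)$-full, where $a\in[\xi''(0),\xi''(1)]$, $\theta\in[1/2,1]$ and $L\ge0$ is an integer.
Let $X\sim\GOE(t)$ with $N^{-1}\le t\le\xi''(1)$, and set
\[
\theta'=\theta-\frac{C_0(L+1)}{Nt}.
\]
For every $r\ge1$, with probability $1-e^{-r^2}$ the matrix $W+X$ is $(a+t,\theta',r\log^5N)$-full.
\end{lemma}

\begin{proof}
We may assume $\theta'>0$. It suffices to find $\nu\le\mu_{\theta,a}$, with mass $M/N$ for an integer $M$, such that
\[
\cN_W(y)\ge N\nu[y,\infty)\quad\forall\,y,\qquad\qquad\nu_t\ge\mu_{\theta',a+t}.
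\]
Indeed, we may then compress to the top $M$ eigenvectors of $W$ and lower their eigenvalues to the quantiles of $\nu$.
Both operations decrease $\cN_{W+X}$, and Lemma~\ref{lem:rigidity} applies to the result.

Let $\ell=(L+1)/N$ and $\lambda_*=2\sqrt{a\theta}$, and let $c_1$ be a small constant.
Suppose first that $\ell>c_1t^3$.
Take $\nu=\mu_{\theta'',a}$, where $\theta''$ is $\theta-C\ell^{2/3}$ rounded down to a multiple of $1/N$.
For large $C$, the measure $\mu_{\theta,a}$ has mass at least $\ell$ above the support of $\nu$, which gives the first requirement.
The second holds for large $C_0$, because $\ell^{2/3}\le c_1^{-1/3}\ell/t$.

Now suppose $\ell\le c_1t^3$.
Write $\mu_{\theta,a}=\nu+\nu'$, where $\nu'$ is the top portion, with mass in $[L/N,\ell]$ chosen to make $M$ an integer.
The first requirement is clear, and $\nu'$ is supported in $[\lambda_*-C\ell^{2/3},\lambda_*]$.
For $\im z>0$ put
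\[
G=G_{\nu_t}(z),\qquad w=z-tG,\qquad u=\max\big(|w-\lambda_*|,\,C\ell^{2/3}\big).
\]
We claim that $u\ge ct^2$, with $c$ independent of $c_1$.
This is clear unless $u$ is small. In that case $\nu$ has mass at least $cu^{3/2}$ on $[\lambda_*-2u,\lambda_*-u]$, and all of it lies within distance $3u$ of $w$.
Then \eqref{eq:subordination} gives $cu^{-1/2}\le1/t$, as claimed.

For small $c_1$ it follows that $u=|w-\lambda_*|$, and that $w$ is at distance at least $u/2$ from the support of $\nu'$.
Let $S=G_{\mu_{\theta,a}}(w)$ and $p=G_{\nu'}(w)$. Then $G=S-p$ and $|p|\le2\ell/u$. Hence
\[
zG-(a+t)G^2=wG-aG^2=\theta-p(w-2aS)-ap^2 .
\]
We have $|w-2aS|^2=|w^2-\lambda_*^2|\le u(u+2\lambda_*)$.
So the right side differs from $\theta$ by at most
\[
C\ell(1+u^{-1/2})+C\ell^2u^{-2}\le C_0\ell/t .
\]
Completing the square gives
\[
\re\big[(z-2(a+t)G)^2\big]\le\re(z^2)-4(a+t)\theta' .
\]
Now let $z$ tend to a real point $y$.
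For almost every $y$, the imaginary part of $z-2(a+t)G$ tends to $2\pi(a+t)$ times the density of $\nu_t$.
Its square is therefore at least $4(a+t)\theta'-y^2$ in the limit. This says precisely that $\nu_t\ge\mu_{\theta',a+t}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:sliced}}

Applying Lemma~\ref{lem:recovery} once per step would accumulate too much error.
Instead we reach each time through a chain of geometrically decreasing intervals, so that older removals have longer to recover.

\begin{proof}[Proof of Proposition~\ref{prop:sliced}]
Let $J=\lceil\log_2n\rceil+1$. A \emph{node} is a pair $(j,t)$ with $0\le j\le J$ and $t\in2^j\mathbb Z\cap[0,n]$.
If $t>0$, its parent is $(j+1,t')$, where $t'$ is the largest multiple of $2^{j+1}$ strictly below $t$.
Thus $t-t'\in\{2^j,2^{j+1}\}$, every node has at most two children, and every chain of parents ends at a node with $t=0$.

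Define recursively
\[
\theta_{j,0}=1,\qquad\theta_{j,t}=\theta_{j+1,t'}-\frac{C_0(L_{j+1,t'}+1)}{N2^j\eta}.
\]
Here, if $\theta_{j,t}\ge1/2$, then $L_{j,t}$ is the least non-negative integer for which $W_t$ is $(a_t,\theta_{j,t},L_{j,t})$-full. Otherwise $L_{j,t}=0$.
We take $\theta_k=\theta_{0,k}$ and $L_k=L_{0,k}$.
A node at level $j+1$ has at most $2^{j+1}$ descendants at level $0$, and all of them occur at later times. Therefore
\begin{equation}
\label{eq:dyadic}
\sum_{i<k}\big(L_i+N\eta(1-\theta_i)\big)\le C\sum_{j\le J}\ \sum_{t\in2^j\mathbb Z\cap[0,k)}(L_{j,t}+1).
\end{equation}

Fix a node with $t>0$.
Using independent entries, extend each GOE increment between times $t'$ and $t$ to the space on which $W_{t'}$ acts.
This exhibits $W_t$ as a compression, of codimension $t-t'$, of $W_{t'}+X$, where $X$ is $\GOE((t-t')\eta)$ given $\cF_{t'}$.
By Lemma~\ref{lem:recovery} and interlacing, $L_{j,t}\le2^{j+1}+1+r\log^5N$ with conditional probability $1-e^{-r^2}$. Hence
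\[
\E\Big[\exp\big((L_{j,t}-2^{j+1})/\log^5N\big)\,\Big|\,\cF_{t'}\Big]\le C .
\]
For fixed $j$, split the times $0<t<k$ according to the parity of $t/2^j$.
Within either class, the time preceding $t$ is at most $t'$, so these conditional bounds multiply.
There are at most $k/2^j$ times in total.
Since $u\ge k$, Markov's inequality gives $\sum_{0<t<k}L_{j,t}\le Cu\log^6N$ with probability $1-2N^{-u}$.

Finally, Lemma~\ref{lem:rigidity} with zero initial matrix bounds $L_{j,0}$ by $u\log^6N$ with probability $1-N^{-u}$.
Summing over the $O(\log N)$ levels in \eqref{eq:dyadic} completes the proof.
\end{proof}

\small
\begin{thebibliography}{OAI26b}

\bibitem[AF59]{AF59} A. Andreotti and T. Frankel. The Lefschetz theorem on hyperplane sections. \emph{Ann. of Math.} 69, 1959.

\bibitem[AL26]{AL26} P. M. Aronow and P. Lopatto. Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model. arXiv:2609.09103, 2026.

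\bibitem[AM22]{AM22} T. Aspelmeier and M. A. Moore. Free energy barriers in the Sherrington--Kirkpatrick model. arXiv:2111.06753.

\bibitem[AZ22]{AZ22} A. Auffinger and Y. Zhou. On properties of the spherical mixed vector $p$-spin model. \emph{Stochastic Process. Appl.} 146, 2022.

\bibitem[Bia97]{Bia97} P. Biane. On the free convolution with a semi-circular distribution. \emph{Indiana Univ. Math. J.} 46, 1997.

\bibitem[BJ18]{BJ18} G. Ben Arous and A. Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.} 361, 2018.

\bibitem[BM01]{BM01} A. Billoire and E. Marinari. Correlation time scales in the Sherrington--Kirkpatrick model. arXiv:cond-mat/0101177, 2001.

\bibitem[CDD13]{CDD13} S. Chatterjee, A. Dembo and J. Ding. On level sets of Gaussian fields. arXiv preprint, 2013.

\bibitem[CK94]{CK94} L. F. Cugliandolo and J. Kurchan. On the out-of-equilibrium relaxation of the Sherrington--Kirkpatrick model. \emph{J. Phys. A} 27, 1994.

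\bibitem[CS17]{CS17} W.-K. Chen and A. Sen. Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. \emph{Comm. Math. Phys.} 350, 2017.

\bibitem[FPV93]{FPV93} S. Franz, G. Parisi and M. A. Virasoro. Free-energy cost for ultrametricity violations in spin glasses. \emph{Europhys. Lett.} 22, 1993.

\bibitem[GT02]{GT02} F. Guerra and F. L. Toninelli. The thermodynamic limit in mean field spin glass models. \emph{Comm. Math. Phys.} 230, 2002.

\bibitem[Gue03]{Gue03} F. Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233, 2003.

\bibitem[HL16]{HL16} J. Huang and B. Landon. Local law and mesoscopic fluctuations of Dyson Brownian motion for general $\beta$ and potential. arXiv:1612.06306, 2016.

\bibitem[HS25]{HS25} B. Huang and M. Sellke. Tight Lipschitz hardness for optimizing mean field spin glasses. \emph{Comm. Pure Appl. Math.} 78, 2025.

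\bibitem[LM00]{LM00} B. Laurent and P. Massart. Adaptive estimation of a quadratic functional by model selection. \emph{Ann. Statist.} 28, 2000.

\bibitem[MY82]{MY82} N. D. Mackenzie and A. P. Young. Lack of ergodicity in the infinite-range Ising spin-glass. \emph{Phys. Rev. Lett.} 49, 1982.

\bibitem[OAI26a]{OAI26a} OpenAI. Stretched-exponential barriers for typical SK initial states. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. A typical-start upper bound for low-temperature SK Glauber dynamics. Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem[Pan13]{Pan13} D. Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem[PT07]{PT07} D. Panchenko and M. Talagrand. On the overlap in the multiple spherical SK models. \emph{Ann. Probab.} 35, 2007.

\bibitem[RM89]{RM89} G. J. Rodgers and M. A. Moore. Distribution of barrier heights in infinite-range spin glass models. \emph{J. Phys. A} 22, 1989.

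\bibitem[Sel24]{Sel24} M. Sellke. On marginal stability in low temperature spherical spin glasses. arXiv preprint, 2024.

\bibitem[Sel25]{Sel25} M. Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621, 2025.

\bibitem[Sub21]{Sub21} E. Subag. Following the ground states of full-RSB spherical spin glasses. \emph{Comm. Pure Appl. Math.} 74, 2021.

\end{thebibliography}

\end{document}
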